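\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\bZ{\mathbb{Z}}\def\bQ{\mathbb{Q}}\def\bR{\mathbb{R}}\def\bC{\mathbb{C}}\def\bP{\mathbb{P}}
\def\cC{\mathcal{C}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cH{\mathcal{H}}\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}\def\cZ{\mathcal{Z}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\MTM}{MTM}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition*}{Definition}
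\newtheorem*{qtn}{Question}

\title{Shafarevich morphisms for arbitrary linear representations on quasi-K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a connected normal complex space which is Zariski open in a compact space of Fujiki class $\cC$, and let $\rho$ be a linear representation of $\pi_1(X)$ over any commutative ring. If every boundary loop has infinite order under $\rho$, we show that all connected compact analytic subspaces of the covering defined by $\ker\rho$ can be contracted by one proper holomorphic fibration. Neither algebraicity, nor compactness, nor semisimplicity is assumed.
\end{abstract}

\section{Introduction}

Shafarevich asked whether universal coverings of projective manifolds are holomorphically convex. The answer is yes when the fundamental group is linear over $\bC$ \cite{Eys,EKPR}, while a counterexample to the general statement has recently been announced \cite{OAI}. The covering attached to a single representation can fail to be holomorphically convex even in rank one. What may survive for such a covering is the Cartan--Remmert contraction.

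\begin{qtn}
Which Galois coverings admit a proper holomorphic map contracting all their connected compact analytic subspaces?
\end{qtn}

For semisimple complex representations, such a map was constructed on projective manifolds in \cite{KR,Eys} and on compact K\"ahler manifolds by Campana, Claudon and Eyssidieux \cite[Proposition 3.14]{CCE}. Brunebarbe \cite{Bru} treated normal algebraic varieties; see also \cite{DYK}. In the algebraic setting, Deng and Yamanoi \cite{DY} then allowed coefficient fields of positive characteristic. Bakker, Brunebarbe and Tsimerman \cite{BBT} allowed all complex local systems, and proved that the resulting morphism is algebraic.

We remove the algebraicity assumption, for all linear representations at once.

\begin{definition*}
A \emph{quasi-K\"ahler space} is a dense Zariski open subset $X$ of a reduced compact complex space $\bar X$ of Fujiki class $\cC$. A \emph{boundary loop} is the image of a small circle by a holomorphic map $v\colon\Delta\to\bar X$ with $v^{-1}(X)=\Delta^*$. For a normal subgroup $H\subset\pi_1(X)$, the pair $(X,H)$ is \emph{maximal} if all boundary loops have infinite order in $\pi_1(X)/H$.
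\end{definition*}

For algebraic $X$ this is the maximality condition of \cite{Bru}. It is empty when $X$ is compact. By a \emph{fibration} we mean a proper surjective holomorphic map with connected fibres between normal spaces.

\begin{thmintro}\label{A}
Let $X$ be a connected normal quasi-K\"ahler space, $R$ a commutative ring and $\rho\colon\pi_1(X)\to\GL_r(R)$ a representation. Let $H$ be a normal subgroup commensurable with $\ker\rho$, and $\tilde X^H\to X$ the associated covering. If $(X,H)$ is maximal, then:
\begin{enumerate}
\item $\tilde X^H$ has a fibration onto a space all of whose compact analytic subsets are finite.
\item There is a fibration $\sh\colon X\to\Sh$ such that a holomorphic map $Z\to X$, with $Z$ compact and connected, lands in a fibre of $\sh$ exactly when $\pi_1(Z)$ has finite image in $\pi_1(X)/H$.
\end{enumerate}
\end{thmintro}

Taking for $R$ a product of fields, one covers every collection of local systems of bounded rank, semisimple or not, in any characteristics. The main theorem of \cite{Bru} is the case where $X$ is algebraic and the local systems are complex and semisimple. The class $\cC$ assumption cannot simply be dropped: on the surfaces of \cite{Ino}, the fundamental group is $\bZ$ and the universal covering contains an infinite connected chain of rational curves.

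Without maximality we obtain a map which need not be proper.

\begin{thmintro}\label{B}
Let $X$ be a connected normal quasi-K\"ahler space and $\rho\colon\pi_1(X)\to\GL_r(R)$ any representation. There is a holomorphic map from $X$ to a complex space which contracts a connected Zariski closed subset $Y$ exactly when $\rho(\pi_1(Y))$ is finite.
\end{thmintro}

As in \cite{Eys,Bru}, we combine archimedean and non-archimedean harmonic maps. As in \cite{EKPR,BBT}, we use mixed structures for the unipotent part. We do not use hyperplane sections, absolute subsets or the $\bC^*$-action on moduli spaces, and we never deform $\rho$ to a variation of Hodge structure. Instead, each fibre of $\sh$ is cut out by local holomorphic functions attached to families of $\lambda$-connections. These families come from the following result, modelled on the algebraic theory of \cite[\S4]{BBT}.

\begin{thmintro}[see Proposition \ref{embed}]\label{C}
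On the complement of a simple normal crossing divisor in a compact K\"ahler manifold, every complex local system embeds in one underlying an admissible variation of mixed twistor structure.
\end{thmintro}

Theorem \ref{C}, and with it the non-semisimple case in characteristic zero, uses Mochizuki's direct image theorem for K\"ahler morphisms \cite{Moc22,Moc25}. We do not construct a compactification of $\Sh$, so no analogue of the algebraicity theorem of \cite{BBT} is claimed.

\section{Quasi-K\"ahler spaces and maximal pairs}

A \emph{Zariski closed} subset of $X$ is the trace of a closed analytic subset of $\bar X$. These sets satisfy the descending chain condition. Their connected components are Zariski closed and have finitely generated fundamental groups. Given a homomorphism $\rho$ on $\pi_1(X)$, the \emph{monodromy} of a connected space mapping to $X$ is the image of its fundamental group under $\rho$. We call $\rho$ maximal if $(X,\ker\rho)$ is. In that case a connected Zariski closed set with finite monodromy is compact, since otherwise it would contain a boundary loop.

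A \emph{log manifold} is the complement of a simple normal crossing divisor $D=\bigcup D_i$ in a connected compact K\"ahler manifold. Morphisms of log manifolds are required to extend to the compactifications. We write $\gamma_i$ for a small loop around $D_i$. Deligne's mixed Hodge theory holds on log manifolds. In particular, logarithmic $1$-forms are closed and inject into $H^1(X,\bC)$, with image $F^1$.

By \cite{Fuj,Var} and Hironaka's theorem, every Zariski closed $Y\subset X$ has a \emph{resolution} $\nu\colon Z\to Y$: a proper surjection from a finite disjoint union of log manifolds, extending to the compactifications. Every path in $Y$ is homotopic to a concatenation of images of smooth paths in $Z$. A holomorphic $1$-form, possibly with values in a bundle, \emph{vanishes along} a locally closed analytic set if its pull-back to every complex manifold mapping to that set is zero. This can be tested on a resolution.

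The next lemma adapts \cite[Proposition 3.5]{Bru}.

\begin{lem}\label{extend}
Let $X$ be a log manifold and let $\rho_1,\dots,\rho_m$ be linear representations of $\pi_1(X)$ over fields. After passing to a finite Galois \'etale cover, one can choose $\bar X$ so that each $\rho_j$ extends to a maximal representation on
$X_j=\bar X\setminus\bigcup_{\rho_j(\gamma_i)\neq1}D_i$,
and so that the $\rho_j$ of characteristic zero have torsion-free image.
\end{lem}

\begin{proof}
Up to conjugacy there are finitely many local fundamental groups $\bZ^k$ at points of $D$. Their images have finite torsion subgroups. By residual finiteness and Selberg's lemma, on a suitable finite cover all local images, and the global images in characteristic zero, are torsion-free. This cover is a log manifold by the Grauert--Remmert extension theorem.

Choose a regular projective subdivision of the cone complex of $(\bar X,D)$ in which the real span of each local kernel meets every cone in a face. The associated toroidal modification is K\"ahler. On it, a local loop $\sum m_i\gamma_i$ with all $m_i>0$ lies in $\ker\rho_j$ only if all these $\gamma_i$ do. This is maximality on $X_j$.
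\end{proof}

\section{Shafarevich morphisms}

Let $X$ be connected, normal and quasi-K\"ahler, and let $\rho\colon\pi_1(X)\to\Gamma$ be surjective. We say that $\rho$ \emph{has a Shafarevich morphism} if both conclusions of Theorem \ref{A} hold for $H=\ker\rho$.

A \emph{test map} is a holomorphic map $g\colon Z\to X$ with finite monodromy, where $Z$ is a connected compact K\"ahler manifold. A \emph{local contraction} at $x\in X$ is a holomorphic map $F$ from an open set $U\ni x$ to a complex space such that:
\begin{itemize}
\item[(i)] the connected component of $x$ in $F^{-1}(F(x))$ is compact and has finite monodromy;
\item[(ii)] $F\circ g$ is locally constant on $g^{-1}(U)$ for every test map $g$.
\end{itemize}

\begin{prop}\label{crit}
A Shafarevich morphism exists if and only if there is a local contraction at every point.
\end{prop}

\begin{proof}
The map $\sh$ is a local contraction everywhere. Conversely, let $F$ be one at $x$, and let $Y$ be the component in (i). Since $Y$ is compact, we can shrink $U$ around $Y$ so that $U$ is connected, has finite monodromy, and is proper over a Stein open set.

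If a test map $g$ meets $U$, each component of $g^{-1}(U)$ is open, and is closed in the preimage of a compact fibre. So $g$ lands in $U$.

Let $\tilde X$ be the covering defined by $\rho$. Each component $\tilde U$ of the preimage of $U$ is finite over $U$, hence holomorphically convex. An irreducible compact analytic subset of $\tilde X$ is finite over its image in $X$, so it is of class $\cC$ and a resolution of it gives a test map. Thus a connected compact analytic set meeting $\tilde U$ lies in $\tilde U$. The fibres of the Remmert reduction of $\tilde U$ are therefore maximal connected compact analytic subsets of $\tilde X$.

Hence these reductions glue to a fibration $\tilde X\to\tilde S$. The target is Hausdorff, since every fibre has arbitrarily small saturated neighbourhoods. By maximality of the fibres, compact analytic subsets of $\tilde S$ are finite.

The group $\Gamma$ acts properly discontinuously on $\tilde S$. Put $\Sh=\Gamma\backslash\tilde S$. A map from a connected compact space has finite monodromy exactly when a finite connected cover of its source lifts to $\tilde X$. This gives the second conclusion.
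\end{proof}

\begin{lem}\label{descend}
Let $X'\to X$ be a proper modification with $X'$ normal and quasi-K\"ahler, or a connected finite Galois \'etale cover. If the pull-back of $\rho$ has a Shafarevich morphism $\sh'\colon X'\to\Sh'$, then $\rho$ has one.
\end{lem}

\begin{proof}
In the first case $\sh'$ contracts the connected fibres of $X'\to X$, so it descends to $X$ by normality. In the second, the Galois group $G$ acts on $\Sh'$ and we obtain $X\to G\backslash\Sh'$. In both cases a fibre of $\sh'$ maps onto a fibre of the new map, with image of finite index on fundamental groups. Every test map of $X$ is dominated by one of $X'$. So the new map is a local contraction everywhere.
\end{proof}

A \emph{$\lambda$-family} on a complex manifold $X$ is a holomorphic vector bundle $\cM$ on $X\times\bC$ with an integrable operator $\mathbb D\colon\cM\to\cM\otimes\Omega^1_X$ such that $\mathbb D(fs)=\lambda s\otimes d_Xf+f\mathbb Ds$. For $\lambda\neq0$, the connection $\mathbb D/\lambda$ defines a local system $L_\lambda$. At $\lambda=0$ we get a Higgs field $\theta$. A harmonic bundle gives a $\lambda$-family, in which $L_\lambda$ has connection $\partial+\bar\partial+\lambda^{-1}\theta+\lambda\theta^*$.

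The following construction is the normalized potential of \cite{DPW}. Loop group period maps were first applied to Shafarevich morphisms by Brunebarbe and Daniel \cite[Appendix D]{Dan}.

\begin{lem}\label{period}
Let $\cM$ be a $\lambda$-family and $Y\subset X$ a connected compact analytic set. Suppose that $\theta$ vanishes along $Y$ and that all $L_\lambda|_Y$ are trivial. Then there is a holomorphic matrix-valued function $F$ near $Y$, zero on $Y$, with $\ker dF=\ker\theta$ in every tangent space.
\end{lem}

\begin{proof}
Let $U$ be a neighbourhood retracting onto $Y$. Choose a frame of $\cM$ on $\{y_0\}\times\bC$, with $y_0\in Y$. Parallel transport extends it to a flat frame $f$ on $U\times\bC^*$. Extend $\cM$ to $U\times\bP^1$ by declaring $f$ to be a frame at $\infty$.

Along $Y$ the connection $\mathbb D/\lambda$ is regular at $\lambda=0$. So $f$ trivializes the extension on $\{y\}\times\bP^1$ for each $y\in Y$. Triviality on $\bP^1$ is an open condition. After shrinking $U$, there is thus a unique holomorphic frame on $U\times\bP^1$ of the form $fg$, with $g=1+F/\lambda+\cdots$ near $\infty$.

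In this frame the matrix of $\mathbb D$ is $\lambda g^{-1}dg$. It is holomorphic for $\lambda\in\bC$ and tends to $dF$ at $\infty$, so it equals $dF$. Setting $\lambda=0$ gives $\theta=dF$.
\end{proof}

\section{Pluriharmonic maps}

Let $K$ be $\bC$ or a non-archimedean local field. Let $\cN$ be the space of hermitian, respectively ultrametric, norms on $K^r$. It is a symmetric space or a Euclidean building, and is complete, locally compact and CAT(0). The Iwasawa retraction $\pi\colon\cN\to\bR^r$ attached to a complete flag is $1$-Lipschitz. It satisfies $\pi(gn)=\pi(n)+(\log|g_{jj}|)_j$ for triangular $g$.

Let $u$ be an equivariant harmonic map from the universal covering of a K\"ahler manifold $X$ to $\cN$.
\begin{itemize}
\item If $K=\bC$, we call $u$ \emph{pluriharmonic} if it defines a harmonic bundle, and we put $P_u=\det(\zeta-\theta)$.
\item Otherwise, $u$ locally takes values in an apartment, outside a closed set of Hausdorff codimension at least two \cite[Theorem 6.4]{GS}. We call $u$ \emph{pluriharmonic} if its coordinates $u_j$ are pluriharmonic on this regular set, and we put $P_u=\prod(\zeta-\partial u_j)$. The coefficients are locally bounded, so they extend holomorphically to $X$.
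\end{itemize}
In both cases the coefficients of $P_u$ are symmetric differentials, and $P_u=\prod(\zeta-\eta_j)$ at each point, for covectors $\eta_j$. A harmonic bundle on a log manifold is \emph{tame} if these differentials are logarithmic. It is \emph{purely imaginary} if moreover the residues of the $\eta_j$ are purely imaginary.

\begin{thm}\label{harm}
Let $X$ be a log manifold and $\rho\colon\pi_1(X)\to\GL_r(K)$ a direct sum of absolutely irreducible representations, with the eigenvalues of the $\rho(\gamma_i)$ in $K$. There is a locally Lipschitz equivariant pluriharmonic map $u$ such that $P_u$ has logarithmic coefficients. If $K=\bC$, the harmonic bundle is purely imaginary.
\end{thm}

For projective $\bar X$, see \cite{Moc07,BDDM}, which build on work of Jost and Zuo. Those proofs use hyperplane sections, so we include one for K\"ahler $\bar X$. The comparison with a model map at infinity comes from these works.

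\begin{proof}
We may assume that $\rho$ is absolutely irreducible and, after blowing up strata, that each $D_i\cap D_j$ is connected or empty. If $D=\emptyset$, a harmonic map exists by \cite{Cor,KS97}, and only Step 4 is needed.

\medskip\noindent\emph{Step 1: the metric.}
Let $s_i$ define $D_i$. Choose metrics for which the functions $t_i=-\log|s_i|^2$ are large, and put $t=\sum t_i$. For a K\"ahler form $\omega_0$ on $\bar X$, the form $\omega=\omega_0-\sum_i\sqrt{-1}\,\partial\bar\partial\log t_i$ is a complete K\"ahler metric of Poincar\'e type.

Cover $\bar X$ by finitely many polydiscs, each relatively compact in a chart where $D=\{z_1\cdots z_k=0\}$. Choose smooth functions $\chi\geq0$ supported in them, with $\sum\chi^2=1$. For $i\leq k$ write $z_i=\exp(-\tau_i/2+\sqrt{-1}\,\vartheta_i)$, so that $t_i-\tau_i$ is smooth on the polydisc.

Let $(\xi_a)$ be the frame formed by $e_i=t_i\partial_{\vartheta_i}$ and $e_i'=t_i\partial_{\tau_i}$ for $i\leq k$, and by the remaining real coordinate fields. Put $w_a=t_i$ if $\xi_a=e_i$, and $w_a=1$ otherwise. A smooth form on $\bar X$ is $O(t_i|z_i|)$ on $e_i$ and $e_i'$. It follows that the Gram matrix $(g_{ab})$ is bounded and uniformly positive, and that
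\begin{equation}\label{gram}
g_{ab}=O(w_a^{-1}w_b^{-1})\quad(a\neq b),\qquad \partial_{\vartheta_i}g_{ab}=O(t_i|z_i|)\quad(\text{all }a,b).
\end{equation}
By Cramer's rule, the inverse $(g^{ab})$ satisfies the same estimates. We write $g^{ii}$ for its diagonal entry at $e_i$. In these coordinates the volume density $J$ is comparable to $\prod t_i^{-2}$.

Choose a flag preserved by the commuting matrices $\rho(\gamma_i)$, $i\leq k$. Let $2\pi v_i\in\bR^r$ be the translation induced by $\gamma_i$, and put $\alpha=\sum v_i\,d\vartheta_i$. Then $|\alpha|^2=\sum g^{ii}t_i^2|v_i|^2+O(1)$.

\medskip\noindent\emph{Step 2: a model map.}
We construct an equivariant locally Lipschitz map $m$ such that, in each polydisc,
\begin{equation}\label{model}
|dm(e_i)|^2\leq t_i^2|v_i|^2+O(\log^2t),\qquad |dm(\xi_a)|=O(\log t)\ \text{ for the other }\xi_a.
\end{equation}
This condition is independent of the chart. Indeed, a change of chart alters $e_i$ and $e_i'$ by $O(t_i|z_i|)$ times logarithmic vector fields, and the other $\xi_a$ by logarithmic vector fields. On such fields $dm=O(\log t)$.

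In one polydisc, split $K^r$ into joint generalized eigenspaces, with a triangular basis in each. If $K$ is non-archimedean, choose a diagonal norm fixed by the unipotent parts of the $\rho(\gamma_i)$, and translate it by $\sum v_i\vartheta_i$ in its apartment. If $K=\bC$, choose commuting logarithms $2\pi A_i$ of the $\rho(\gamma_i)$, with one eigenvalue on each block. Apply $\exp(\sum\vartheta_iA_i)\,\delta$ to the standard norm, where $\delta=\mathrm{diag}(t^r,\dots,t)$. The off-diagonal part of $\delta^{-1}A_i\delta$ is $O(1/t)$ and is orthogonal to the diagonal. So \eqref{model} holds in both cases.

Two maps satisfying \eqref{model} are at distance $O(\log t)$, by integration along radial paths. Their geodesic interpolation with a weight $h\in C^\infty(\bar X)$ satisfies
\[|dm(\xi)|\leq\max(|dm_1(\xi)|,|dm_2(\xi)|)+|\xi h|\,d(m_1,m_2).\]
Since $e_ih=O(t_i|z_i|)$, it again satisfies \eqref{model}. Thus the local maps can be glued. By \eqref{gram}, the energy density of the resulting map satisfies $e(m)\leq|\alpha|^2+O(\log^2t)$, and $\log^2t$ is integrable.

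\medskip\noindent\emph{Step 3: a harmonic map.}
Let $u$ be equivariant and of locally finite energy. In a polydisc, the function $\psi=\pi\circ u-\sum v_i\vartheta_i$ is single-valued. As $\pi$ is $1$-Lipschitz, the pull-back metric of $u$ is $(\alpha+d\psi)^2+b$ for a quadratic form $b\geq0$. Put
\[q(u)=|d\psi|^2+\tr b=e(u)-|\alpha|^2-2\langle\alpha,d\psi\rangle.\]
We claim that, on the regions $\{\text{all }\tau_i\leq L\}$ and uniformly in $L$ and $u$,
\begin{equation}\label{linear}
\Big|\int\chi^2\langle\alpha,d\psi\rangle\Big|\leq C\int\chi|d\psi|.
\end{equation}
The off-diagonal terms satisfy this by \eqref{gram}. The $i$-th diagonal term is the coordinate integral of $G\,\partial_{\vartheta_i}\langle v_i,\psi\rangle$, where $G=\chi^2g^{ii}t_i^2J$. It does not change if we subtract from $G$ its minimum $G_0$ on each $\vartheta_i$-circle. By \eqref{gram},
\[G-G_0\leq2\sqrt G\,(\sqrt G-\sqrt{G_0})=O(\chi t_i^3|z_i|J),\]
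which proves \eqref{linear}.

Solve the equivariant Dirichlet problem with boundary values $m$ on an exhaustion of $X$ by smooth compact domains \cite{KS93}. Extend the solutions $u_l$ by $m$. Then $\int(e(u_l)-e(m))\leq0$. For $L$ large, Step 2 and \eqref{linear} give
\[\sum\int\chi^2q(u_l)\leq C+C\sum\int\chi\,q(u_l)^{1/2},\]
the sums running over the polydiscs. The volume is finite, so $\sum\int_X\chi^2q(u_l)$ is bounded independently of $l$. The $u_l$ are therefore locally uniformly Lipschitz \cite[Theorem 2.4.6]{KS93}.

By Burnside's theorem, finitely many $\rho(\gamma)$ span the matrix algebra. So the elementary matrices have bounded operator norms for the norms $u_l(x_0)$, where $x_0$ is a base point. After multiplying each $u_l$ by a scalar, which does not change $q(u_l)$, these norms stay in a compact set. A subsequence converges locally uniformly to a harmonic map $u$ \cite{KS97}. By lower semicontinuity,
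\begin{equation}\label{finite}
\sum\int_X\chi^2q(u)<\infty.
\end{equation}

\medskip\noindent\emph{Step 4: pluriharmonicity.}
We may assume $n=\dim X\geq2$. Put $d^c=\sqrt{-1}(\bar\partial-\partial)$ and $\Psi=\langle du\wedge d^cu\rangle$. The Siu--Sampson formula reads
\begin{equation}\label{bochner}
\int\kappa\,Q\,\omega^n=\int dd^c\kappa\wedge\Psi\wedge\omega^{n-2}\qquad(\kappa\in C_c^\infty(X)),
\end{equation}
where $Q\geq0$, and $Q=0$ exactly when $u$ is pluriharmonic. For buildings, the integration by parts across the singular set is that of \cite[Theorems 6.4 and 7.2]{GS}. Take $\kappa=f(t/L)$, where $f\geq0$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We show that the right side tends to zero as $L\to\infty$.

Put $a_{ij}=\langle v_i,v_j\rangle$ if $D_i\cap D_j\neq\emptyset$, and $a_{ij}=0$ otherwise. This is well defined because $D_i\cap D_j$ is connected. Let $\Psi_0=\frac14\sum a_{ij}\,dt_i\wedge d^ct_j$. By \eqref{finite}, the form $\Psi-\Psi_0$ is a sum of an $L^1$ form and of terms $dt_i\wedge\beta$ and $d^ct_i\wedge\beta$ with $\beta\in L^2$.

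The form $dd^c\kappa$ is uniformly bounded and supported in $\{L\leq t\leq2L\}$. Moreover
\[|dd^c\kappa\wedge dt_i|+|dd^c\kappa\wedge d^ct_i|\leq C\Big(1+L^{-1}\sum_{j\neq i}t_it_j\Big),\]
and the right side has bounded $L^2$ norm on $\{t\leq2L\}$. So the contribution of $\Psi-\Psi_0$ to \eqref{bochner} tends to zero.

The form $dd^ct_i$ extends smoothly to $\bar X$ and represents a fixed multiple of $[D_i]$. Also $\omega-\omega_0$ is the differential of a bounded form. By Stokes' theorem, the contribution of $\Psi_0$ tends to a constant times
\[\sum_{i,j}a_{ij}\,[D_i]\cdot[D_j]\cdot[\omega_0]^{n-2}.\]
This number is zero. Indeed, let $U$ be a small regular neighbourhood of $D_i$. On $U\setminus D$ the local system is the sum of the generalized eigenspaces $E_\mu$ of $\gamma_i$. The class $\sum_\mu\log|\mu|\cdot\log|\det E_\mu|\in H^1(U\setminus D,\bR)$ takes the value $4\pi^2a_{ij}$ on $\gamma_j$. By the Gysin sequence, $\sum_ja_{ij}[D_j]$ vanishes on $U$, hence on $D_i$. Thus $Q=0$.

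\medskip\noindent\emph{Step 5: the boundary.}
For a local logarithmic holomorphic vector field $\xi$ we have $|du(\xi)|^2\leq C(1+q(u))$. So if $p$ is the coefficient of $P_u$ in $\mathrm{Sym}^j\Omega^1_X$, then $|p(\xi)|^{2/j}$ is integrable for the Poincar\'e volume near each point of $D$. The sub-mean value inequality excludes poles and essential singularities. Hence $p$ is logarithmic.

Finally let $K=\bC$ and $\theta_i=\theta(z_i\partial_{z_i})$. Since $\alpha(e_i')=0$, every eigenvalue $\mu$ of $\theta_i$ satisfies
$t_i^2|2\,\mathrm{Re}\,\mu|^2\leq t_i^2|\theta_i+\theta_i^*|^2\leq Cq(u)$.
As $t_i^2$ is not integrable near any point of $D_i$, we get $\mathrm{Re}\,\mu=0$ on $D_i$.
\end{proof}

\section{Katzarkov--Zuo reductions}

We keep the notation of Theorem \ref{harm}. The construction below is the usual one, as in \cite{Eys}. We use it at the archimedean places too.

\begin{prop}\label{KZ}
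There is a holomorphic map $\sigma$ on $X$, with Zariski closed fibres, which is constant on test maps and has the following property. If $Y$ is a connected Zariski closed subset of a fibre, then $\rho(\pi_1(Y))$ is bounded when $K\neq\bC$, and $\theta$ is nilpotent on a resolution of $Y$ when $K=\bC$.
\end{prop}

\begin{proof}
The ordered tuples of roots of $P_u$ form an analytic subset of $\Omega^1_{\bar X}(\log D)^{\oplus r}$, finite over $\bar X$. Let $\Sigma$ be the normalization of a component dominating $\bar X$, and $G$ its stabilizer in the symmetric group. Then $G\backslash\Sigma=\bar X$. An equivariant resolution of $\Sigma$ gives a log manifold $\hat X$, proper over $X$, on which the $\eta_j$ are logarithmic $1$-forms.

Let $I\subset H^1(\hat X,\bQ)$ be the smallest mixed Hodge substructure whose complexification contains the $\eta_j$. It defines a quotient $a\colon\hat X\to A=(F^1I)^\vee/H_1(\hat X,\bZ)$ of the quasi-Albanese map. This map is meromorphic at infinity \cite{NW}, so its fibres are Zariski closed. The kernel of a pull-back on $H^1$ is a mixed Hodge substructure. Hence $a$ is constant on a log manifold mapping to $\hat X$ exactly when all $\eta_j$ pull back to zero.

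In particular $a$ contracts the fibres of $\hat X\to\Sigma$, and descends to $\sigma\colon X\to G\backslash A$. For a morphism $g\colon Z\to X$ of log manifolds, $\sigma\circ g$ is constant exactly when $g^*P_u=\zeta^r$.

Let $K=\bC$. The assertion on $Y$ is now clear. On a finite cover of the source of a test map, $u$ is single-valued and the functions $d(u,y)^2$ are plurisubharmonic. So $u$ is constant there, and $g^*\theta=0$.

Let $K\neq\bC$. The form $\beta=\sqrt{-1}\sum\eta_j\wedge\bar\eta_j$ is continuous. The inequality $\sqrt{-1}\,\partial\bar\partial\,d(u,y)^2\geq\beta$ holds on the regular set by convexity. It then holds everywhere, since $u$ is locally Lipschitz and the singular set has codimension at least two. The maximum principle gives $g^*\beta=0$ for test maps $g$. Finally, the length of the image under $u$ of a smooth path is at most a constant times its $\beta$-length. This holds for almost all local translates of the path, hence for the path itself by continuity. So $u$ is constant on each component of the preimage of $Y$, and $\pi_1(Y)$ fixes a norm.
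\end{proof}

\section{Variations of mixed twistor structure}

\subsection{Results of Mochizuki}

We use Simpson's notion \cite{Sim97} in the form of Sabbah's triples \cite{Sab}. A \emph{variation of twistor structure} $\cE$ consists of two $\lambda$-families $\cM,\cM^c$ and of isomorphisms $L_\lambda\simeq\overline{L^c_{-\lambda}}$ for $|\lambda|=1$, continuous in $\lambda$. For a triple $(\cM',\cM'',C)$, the two families are $\cM''$ and the dual of $\cM'$. We denote their Higgs fields by $\theta,\theta^c$. Over a point, this is a gluing datum for a bundle on $\bP^1$, the second chart being identified through $\lambda\mapsto-1/\bar\lambda$.

The variation is \emph{mixed} if it has a finite increasing filtration $W$ such that $\Gr^W_k$ is the variation of a harmonic bundle tensored with $\mathcal O_{\bP^1}(k)$. It is \emph{constant} if it is pulled back from a mixed twistor structure on a point. Its underlying local system is $L_1$. On a log manifold, \emph{admissible} will mean admissible in the sense of \cite[Chapter 9]{Moc15}, with tame purely imaginary graded pieces. We need only the following properties.

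\begin{thm}[Mochizuki]\label{MTM}
Let $X=\bar X\setminus D$ be a log manifold.
\begin{enumerate}
\item Admissible variations form an abelian category, in which morphisms are strict for $W$ and the functors $\cM,\cM^c,L_\lambda$ are exact and faithful. It contains the tame purely imaginary harmonic bundles. Admissibility is preserved by tensor products, duals, and pull-back by morphisms of log manifolds.
\item Near $\lambda=0$, the bundles $\cM,\cM^c$ have logarithmic extensions to $\bar X$, which are exact functors of $\cE$ and are trivial for constant $\cE$. If all $L_\lambda(\Gr^W\cE)$ have trivial local monodromy, then $(\gamma_i-1)W_kL_\lambda\subset W_{k-2}L_\lambda$.
\item For a compact K\"ahler manifold $M$, let $\MTM(M)$ be the abelian category of regular purely imaginary mixed twistor $\mathcal D$-modules. Specialization at $\lambda=1$ is an exact faithful functor to perverse sheaves. These categories are stable under the localizations $[*H]$ and $[!H]$ along hypersurfaces, and under the cohomological direct images by holomorphic maps. These operations specialize to the topological ones. The admissible variations on $X$ are the restrictions of those objects of $\MTM(\bar X)$ whose perverse sheaf is a shifted local system on $X$.
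\end{enumerate}
\end{thm}

See \cite[Chapters 7 and 9--11]{Moc15}, and \cite[\S4]{BBT} for the purely imaginary case. That condition makes $\lambda=1$ a generic value, because $(a,\alpha)\mapsto\alpha-a-\bar\alpha$ is injective on $\bR\times\sqrt{-1}\,\bR$; this is why specialization commutes with localization. The only global statement is stability under direct images. For K\"ahler morphisms it is proved in \cite{Moc22}, and is stated for mixed modules in \cite[Theorem 2.4]{Moc25}.

\subsection{Extensions of constant variations}

Let $Y\subset X$ be connected and Zariski closed, with resolution $\nu\colon Z\to Y$. A \emph{primitive} on $Y$ is a continuous function $\varphi$ on the universal covering of $Y$, taken modulo constants, which changes by constants under deck transformations and whose differential on $Z$ is a logarithmic $1$-form. We call it \emph{of the first kind} if that form has no poles. Its periods define a class $[\varphi]\in H^1(Y,\bC)$. The map $\varphi\mapsto[\varphi]$ is injective, since exact logarithmic forms vanish. For a space $\Omega$ of primitives, $\Omega_0$ denotes the subspace of those of the first kind. By Hodge decomposition on $\bar Z$,
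\begin{equation}\label{hodge}
[\Omega_0]\cap\overline{[\Omega_0]}=0.
\end{equation}

Let $\cE$ be admissible on $X$, and assume that all $L_\lambda(\Gr^W\cE)|_Y$ are trivial. A \emph{two-step subvariation} $\cF$ over $Y$ is a family of mixed twistor substructures $\cF_y\subset\cE_y$, for $y\in Y$, with exact sequences
\[0\to A\to\cF_y\to B\to0\]
which pull back to an exact sequence of admissible variations on $Z$, with $A$ and $B$ constant. Each $L_\lambda(\cF)$ is an extension of trivial local systems on $Y$. Denote its class by
\[c(\lambda)\in H^1(Y,\bC)\otimes\Hom(B,A)_\lambda .\]
By the \emph{coordinates} of such a class we mean its images in $H^1(Y,\bC)$ under linear forms on the second factor.

Let $b$ be a section of $\cM(B)$ over $\bC$. Lift it at a base point, and transport the lift flatly for $\lambda\neq0$. If $b'$ is a local holomorphic lift on $Z$, the flat lift has the form $b'-\lambda^{-1}\int\mathbb Db'$. So it has at most a simple pole at $\lambda=0$. The residue is a continuous function on the universal covering of $Y$, with values in the fibre of $A$ at $0$. Its differential on $Z$ is $-\theta(b)$, which is logarithmic by Theorem \ref{MTM}(2). Its periods are given by the residue of $c$ at $0$.

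Let $\Omega(\cF)$ be the space of primitives spanned by the components of these functions, for both $\cM$ and $\cM^c$. Its elements are locally constant on every locally closed analytic subset of $Y$ along which the Higgs fields $\theta,\theta^c$ of $\cE$ vanish.

\begin{lem}\label{liouville}
Put $\Omega=\Omega(\cF)$.
\begin{enumerate}
\item $[\Omega]$ lies in the span of the coordinates of the $c(\lambda)$ and of their conjugates.
\item All coordinates of all $c(\lambda)$ lie in $[\Omega]+\overline{[\Omega_0]}$.
\item If $c(1)=0$, then $c=0$ and $\Omega=0$.
\end{enumerate}
\end{lem}

\begin{proof}
On the unit circle, the extension classes for $\cM$ and $\cM^c$ correspond under conjugation. Cauchy's formula for the residues gives (1).

Together these classes form a section $c$ of $H^1(Y,\bC)\otimes W_{-1}\Hom(B,A)$ over $\bP^1$. It has at most simple poles at $0$ and $\infty$, with polar parts in $[\Omega]$ and $\overline{[\Omega]}$ respectively. By Theorem \ref{MTM}(2), its image in $\Gr^W_{-1}$ vanishes on the boundary loops of $Z$. So the polar parts of that image lie in $[\Omega_0]$ and $\overline{[\Omega_0]}$.

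Now $\Gr^W_{-k}$ is a sum of copies of $\mathcal O(-k)$. A section of $\mathcal O(-k)$ with at most simple poles at $0$ and $\infty$ has the form
\[a\lambda^{-1}+a'\quad(k=1),\qquad a\lambda^{-1}\quad(k=2),\qquad 0\quad(k\geq3).\]
Working modulo $[\Omega]+\overline{[\Omega_0]}$, we see successively for $k=1,2,\dots$ that the image of $c$ in $\Gr^W_{-k}$ vanishes. This proves (2). If $c(1)=0$, the same induction works without taking a quotient, using \eqref{hodge} for $k=1$. Thus $c=0$, and $\Omega=0$ by (1).
\end{proof}

\begin{cor}\label{rigid}
An admissible variation on a log manifold with trivial $L_1$ is constant.
\end{cor}

\begin{proof}
Suppose first that it is pure. For a nonzero flat section $w$, the function $\log|w|$ is plurisubharmonic. On discs transverse to $D$ it is $o(-\log|z|)$, because the residues are purely imaginary \cite{Sim90,Moc07}. It therefore extends to $\bar X$ and is constant. So the metric is constant.

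In general, induction on the length of $W$ shows that the variation is an extension of constant ones. By Lemma \ref{liouville}(3) with $Y=X$, all monodromies are trivial and both Higgs fields vanish. Parallel transport for $\mathbb D/\lambda$ then trivializes both families.
\end{proof}

\subsection{Fixed parts and universal extensions}

\begin{prop}\label{univ}
Let $\cW$ be admissible on a log manifold $X$, and put $L=L_1(\cW)$.
\begin{enumerate}
\item $H^0(X,L)$ underlies a constant subvariation of $\cW$.
\item There is an exact sequence $0\to\cW\to\cU\to\cH\to0$ of admissible variations, with $\cH$ constant, whose connecting map $L_1(\cH)\to H^1(X,L)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $x_0\in X$. Blow up $\bar X\times\bP^1\times\bar X$ along the disjoint submanifolds $\{(x,0,x)\}$ and $\{(x_0,\infty,x)\}$. The result is a compact K\"ahler manifold $M$ with exceptional divisor $E$. Let $q,p\colon M\to\bar X$ be the first and last projections. The divisor $q^{-1}D+E$ has simple normal crossings, and $p$ is topologically locally trivial over $X$, compatibly with this divisor.

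Put $T=(q^*\cW)[*q^{-1}D]$. Since $E$ is transverse to $q^{-1}D$, there is an exact sequence
\[0\to T_E\to T[!E]\to T\to0\]
in $\MTM(M)$. On $p^{-1}(X)$, the module $T$ is smooth near $E$, so $T_E$ is the direct image of $q^*\cW|_E$, up to a Tate twist. Both components of $E$ are projective bundles over $\bar X$. Hence the lowest direct image of $T_E$ on $X$ is $\cW\oplus\cW_{x_0}$, up to the same twist, which we undo.

The long exact sequence for $p$ thus gives an exact sequence of admissible variations
\[0\to\cH^0\to\cW\oplus\cW_{x_0}\to\cU .\]
At $\lambda=1$ and at $x\in X$, it is the beginning of the cohomology sequence of the pair $(X\times\bP^1,\{(x,0),(x_0,\infty)\})$ with coefficients in $L$. The image of $\cH^0$ in $\cW$ has local system $H^0(X,L)$, and is constant by Corollary \ref{rigid}. This proves (1).

The space $L_1(\cU)_x$ classifies $L$-torsors on $X$ with one marked point over $x$ and one over $x_0$. So $\cW\to\cU$ is injective. Its cokernel $\cH$ has the trivial local system $H^1(X,x_0;L)$, and is therefore constant. The preimage in $L_1(\cU)$ of the class of a pointed torsor is that torsor itself. This proves (2).
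\end{proof}

For a local system $L$ on $Y$, let $L^{(1)}\subset L^{(2)}\subset L$ be the subsystems defined by $L^{(1)}=H^0(Y,L)$ and $L^{(2)}/L^{(1)}=H^0(Y,L/L^{(1)})$.

\begin{cor}\label{socle}
Let $\cE$ and $Y$ be as in the previous subsection, and $L=L_1(\cE)|_Y$. There is a two-step subvariation $\cE^{(2)}$ over $Y$ whose exact sequence at $\lambda=1$ is $0\to L^{(1)}\to L^{(2)}\to L^{(2)}/L^{(1)}\to0$.
\end{cor}

\begin{proof}
Take the direct sum of the fixed parts of $\nu^*\cE$ on the components of $Z$. Each $z\in Z$ gives an evaluation morphism from this mixed twistor structure to $\cE_{\nu(z)}$. Let $A$ be the substructure on which the evaluations at $z$ and $z'$ agree whenever $\nu(z)=\nu(z')$. Its fibre at $1$ is $H^0(Y,L)$, so it injects into every $\cE_y$. Repeat the construction with the quotients $\cE_y/A$ to obtain $B$, and take the preimage of $B$.
\end{proof}

Fix a set $\cZ$ of morphisms from log manifolds to $X$, and a connected Zariski closed set $Y_0\subset X$. Define two classes:
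\begin{itemize}
\item $\cR$ consists of the complex local systems on $X$ which are trivial on all members of $\cZ$, and whose composition factors are trivial on $Y_0$.
\item $\cT$ consists of the admissible variations $\cE$ such that $L_1(\cE)$ is trivial on all members of $\cZ$, and $L_1(\Gr^W\cE)$ is trivial on $Y_0$.
\end{itemize}

\begin{prop}\label{embed}
If $\cE\in\cT$, then $L_\lambda(\Gr^W\cE)|_{Y_0}$ is trivial and $L_\lambda(\cE)\in\cR$ for all $\lambda\neq0$. Conversely, every $L\in\cR$ embeds in $L_1(\cE)$ for some $\cE\in\cT$.
\end{prop}

Theorem \ref{C} is the case where $\cZ$ is empty and $Y_0$ is a point.

\begin{proof}
By Corollary \ref{rigid}, $\cE$ is constant on the members of $\cZ$, and the Higgs field of $\Gr^W\cE$ vanishes along $Y_0$. So the connections of these harmonic bundles along $Y_0$ do not depend on $\lambda$. This gives the first assertion.

For the second we use induction on the length. Write $0\to L'\to L\to V\to0$, with $V$ simple and $L'\subset L_1(\cE')$ for some $\cE'\in\cT$. By Theorem \ref{harm}, $V=L_1(\cV)$ for a pure $\cV\in\cT$. Put $\cW=\cV^\vee\otimes\cE'$, and let $\varepsilon\in H^1(X,L_1(\cW))$ be the class of the push-out of $L$. If $\varepsilon=0$, take $\cE=\cE'\oplus\cV$.

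Otherwise take $\cU$ and $\cH$ as in Proposition \ref{univ}, and $h\in L_1(\cH)$ mapping to $\varepsilon$. For $g\in\cZ$, let $\cH_g\subset\cH$ be the image of the fixed part of $g^*\cU$. Its fibre at $1$ contains $h$, because $g^*\varepsilon=0$. Put $\cH'=\bigcap_g\cH_g$, and let $\cU'$ be its preimage in $\cU$. Then $\cU'\in\cT$.

Push out $\cU'\otimes\cV$ along the evaluation $\cW\otimes\cV\to\cE'$. We obtain an extension $\cE\in\cT$ of $\cH'\otimes\cV$ by $\cE'$. The preimage of $h\otimes V$ in $L_1(\cE)$ has class $\varepsilon$, so it contains $L$.
\end{proof}

\section{Proof of Theorem \ref{A}}

\subsection{The semisimple case}

\begin{prop}\label{ss}
Let $X$ be a log manifold, $k$ a finitely generated field, and $\rho\colon\pi_1(X)\to\GL_r(k)$ a maximal direct sum of absolutely irreducible representations. In characteristic zero, assume that its image is torsion-free. Then $\rho$ has a Shafarevich morphism.
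\end{prop}

\begin{proof}
Enlarge $k$ so that it contains the eigenvalues of the $\rho(\gamma_i)$. Each embedding $\iota$ of $k$ in $\bC$ or in a non-archimedean local field gives a map $\sigma_\iota$, by Proposition \ref{KZ}. Fix $x\in X$, and let $Y'$ be the connected component of $x$ in the intersection of the fibres of all $\sigma_\iota$. By noetherianity, finitely many $\sigma_\iota$ give the same intersection. Let $\sigma$ be their product.

The eigenvalues of elements of $\rho(\pi_1(Y'))$ are integral over the prime ring. Indeed, if $\mu$ is not integral, then $k(\mu)$ embeds in a non-archimedean local field with $|\mu|>1$. To see this, first embed the field generated by $\mu$, and then use that local fields have infinite transcendence degree, as in \cite{Tit}. Such an embedding contradicts Proposition \ref{KZ}.

In positive characteristic, $\rho(\pi_1(Y'))$ is thus a finitely generated linear torsion group, hence finite by Schur's theorem. By maximality $Y'$ is compact, so $\sigma$ is a local contraction at $x$.

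Assume now that $k$ has characteristic zero. Extend to $k$ each complex embedding of the number field $k\cap\bar\bQ$, and let $\rho'$ be the sum of the resulting conjugates of $\rho$. The group $\Gamma'=\rho'(\pi_1(Y'))$ has integer traces. Let $u$ be the sum of the corresponding pluriharmonic metrics, and let $Z\to Y'$ be a resolution.

The Higgs field is nilpotent on $Z$. On a disc, a nilpotent Higgs field of a harmonic bundle is bounded for the Poincar\'e metric by a constant depending only on the rank \cite[\S2]{Sim90}. Hence $|du|$ is bounded for a Poincar\'e type metric on $Z$. In particular, the eigenvalues of the local monodromies on $Z$ have modulus one.

\medskip\noindent\emph{The group $\Gamma'$ is discrete.}
Let $L$ be a subsystem of $\rho'|_{Y'}$, and $w$ a multivalued flat generator of $\det L$. On a component of $Z$, the periods of $\log|w|$ vanish on boundary loops. So they are the periods of a multivalued pluriharmonic function $h$ on its compactification. On any holomorphic disc, the Laplacian of $\log|w|$ is a positive multiple of the squared norm of the second fundamental form of $L^\perp$ \cite{Cor}.

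Thus $\log|w|-h$ is plurisubharmonic, and it is $O(\log t)$ by the bound on $du$. It extends to the compactification and is constant. Therefore $L^\perp$ is flat on $Z$, hence on $Y'$. This shows that $\Gamma'$ acts semisimply.

The trace form on the algebra spanned by $\Gamma'$ is then nondegenerate. For a basis $g_1,\dots,g_m\in\Gamma'$ of this algebra, the linear injection $g\mapsto(\tr gg_j)_j$ sends $\Gamma'$ into $\bZ^m$. So $\Gamma'$ is discrete.

\medskip\noindent\emph{The fibres of $\bar u\colon Y'\to\Gamma'\backslash\cN$ are compact and analytic.}
Suppose that a sequence in $Z$, lying over the class of $y\in\cN$, tends to a boundary point. The small circles through its points around one boundary divisor have lengths tending to zero. So conjugates in $\Gamma'$ of that local monodromy move $y$ arbitrarily little. By discreteness one of them fixes $y$ and has finite order. This contradicts maximality, so the fibres are compact.

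For a tangent vector $\xi$ to $Z$, the condition $du(\xi)=0$ says that $\theta(\xi)$ is skew-hermitian. As it is nilpotent, this means $\theta(\xi)=0$. Apply Lemma \ref{period} on $Z$ to a single point. It gives a holomorphic germ $F_0$ with $\ker dF_0=\ker du$. Real analytic sets are locally connected by piecewise $C^1$ arcs, so the level sets of $u$ and $F_0$ through the point have the same germ. As $Z\to Y'$ is proper, the fibres of $\bar u$ are complex analytic.

\medskip
Let $Y$ be the connected component of $x$ in its fibre of $\bar u$. Its monodromy fixes a point of $\cN$, so it is finite, hence trivial. The Higgs field vanishes along $Y$, so all $L_\lambda|_Y$ are trivial. Let $F$ be given by Lemma \ref{period}.

The component of the fibre of $(\sigma,F)$ containing $Y$ lies in $Y'$, and $u$ is locally constant on it. So it equals $Y$. Condition (ii) holds because $\sigma$ is constant, and $\theta$ vanishes, on test maps. Thus $(\sigma,F)$ is a local contraction at $x$, and Proposition \ref{crit} applies.
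\end{proof}

\subsection{Arbitrary complex local systems}

\begin{prop}\label{mixed}
Let $X\subset X'$ be log manifolds with the same compactification. Let $\rho$ be a maximal complex representation of $\pi_1(X)$ whose semisimplification extends to a maximal representation on $X'$. Assume that both have torsion-free image. Then $\rho$ has a Shafarevich morphism.
\end{prop}

\begin{proof}
Let $s$ be the Shafarevich morphism of the semisimplification on $X'$, given by Proposition \ref{ss}. Fix $x\in X$, and let $Y_0$ be the component of $x$ in $X\cap s^{-1}(s(x))$. It is Zariski closed, and the semisimplification is trivial on it. Define $\cR$ and $\cT$ using $Y_0$ and the set $\cZ$ of test maps for $\rho$. Then $\rho\in\cR$.

Consider the pairs $(Y,\cE)$, where $\cE\in\cT$ and $Y\subset Y_0$ is a connected Zariski closed set containing $x$, such that:
\begin{quote}
$(*)$ every connected locally closed analytic subset of $Y_0$ which meets $Y$, and along which both Higgs fields of $\cE$ vanish, is contained in $Y$.
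\end{quote}
The pair $(Y_0,0)$ is one of them. Choose one with $Y$ minimal.

\medskip\noindent\emph{The representation $\rho$ is trivial on $Y$.}
Suppose that it is not. Let $I\subset H^1(Y,\bC)$ be spanned by the coordinates of the extension classes of the systems $(L|_Y)^{(2)}$, for all $L\in\cR$. It is nonzero, because $\rho|_Y$ is unipotent and nontrivial. It is defined over $\bQ$, because $\cR$ is stable under $\mathrm{Aut}(\bC)$. Note that any subsystem of $L|_Y$ which is an extension of trivial systems lies in $(L|_Y)^{(2)}$, so its coordinates lie in $I$.

Put $\Omega=\sum_{\cE'\in\cT}\Omega(\cE'^{(2)})$. This space is finite dimensional, since it injects into $H^1(Y,\bC)$. The first half of Proposition \ref{embed} and Lemma \ref{liouville}(1) give $[\Omega]\subset I$. The second half, Corollary \ref{socle} and Lemma \ref{liouville}(2) give $I\subset[\Omega]+\overline{[\Omega_0]}$. Since $I$ is stable under conjugation,
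\[I=[\Omega]+\overline{[\Omega_0]}.\]
Let $Z\to Y$ be a resolution. There are two cases.
\begin{itemize}
\item Suppose $\Omega_0\neq0$. The classes in $I$ which vanish on the boundary loops of $Z$ form a rational subspace, and this subspace is $[\Omega_0]\oplus\overline{[\Omega_0]}$. So the periods form a lattice in $\Omega_0^\vee$. The primitives in $\Omega_0$ define a nonconstant continuous map $a$ from $Y$ to the quotient torus, which is holomorphic on $\bar Z$.
\item Suppose $\Omega_0=0$. Then $[\Omega]=I$ is rational and nonzero. Choose $\varphi\neq0$ in $\Omega$ with periods in $2\pi\sqrt{-1}\,\bZ$. Then $a=e^\varphi$ is a nonconstant continuous function on $Y$, which is meromorphic on $\bar Z$.
\end{itemize}
In both cases the fibres of $a$ are Zariski closed. Let $Y_1\subsetneq Y$ be the component of $x$ in its fibre. Choose $\cE_1,\dots,\cE_m\in\cT$ whose primitives span $\Omega$. The map $a$ is constant on every connected locally closed analytic subset of $Y$ along which their Higgs fields vanish. So $(Y_1,\cE\oplus\cE_1\oplus\dots\oplus\cE_m)$ satisfies $(*)$. This contradicts minimality.

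\medskip\noindent\emph{The local contraction.}
By maximality $Y$ is compact, and the components of its resolution are test maps. By Corollary \ref{rigid}, both Higgs fields of $\cE$ vanish along $Y$. Thus $\Omega(\cE^{(2)})=0$, and the extension class of $\cE^{(2)}$ vanishes by Lemma \ref{liouville}(2). For $L=L_1(\cE)|_Y$ this gives $L^{(2)}=L^{(1)}$. As $L$ is unipotent, $L=L^{(1)}$. So $\cE|_Y$ equals the constant structure $A$ of Corollary \ref{socle}, and all $L_\lambda$ and $L^c_\lambda$ are trivial on $Y$.

Lemma \ref{period}, applied to $\cM$ and $\cM^c$, gives maps $F$ and $F^c$ near $Y$. By $(*)$, the set $Y$ is a connected component of a fibre of $(s,F,F^c)$. On a test map $s$ is constant, and both Higgs fields vanish by Corollary \ref{rigid}. Hence $(s,F,F^c)$ is a local contraction at $x$.
\end{proof}

\subsection{The general case}\label{general}

By Proposition \ref{crit}, both the hypothesis and the conclusion of Theorem \ref{A} depend only on which finitely generated subgroups of $\pi_1(X)$ have finite image. We may therefore take $H=\ker\rho$, and modify $\rho$ in any way that preserves this class of subgroups.

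We may assume that $R$ is finitely generated. By primary decomposition, it embeds in a finite product of artinian local rings $R_j$ with finitely generated residue fields $k_j$.
\begin{itemize}
\item If $k_j$ has characteristic zero, then $R_j$ is finite dimensional over a coefficient field. So $\GL_r(R_j)$ embeds in some $\GL_N(\bC)$.
\item If $k_j$ has positive characteristic, the kernel of $\GL_r(R_j)\to\GL_r(k_j)$ is nilpotent of finite exponent, hence locally finite. The same holds for unipotent groups over $\bar k_j$. So we may reduce to $k_j$, pass to a finite extension, and semisimplify.
\end{itemize}
Thus $\rho$ is replaced by finitely many representations $\rho_j$. Each is either complex, or a sum of absolutely irreducible representations over a finitely generated field of positive characteristic.

Maximality is preserved by resolutions and finite \'etale covers. By Lemma \ref{descend}, we may assume that $X$ is a log manifold on which the conclusion of Lemma \ref{extend} holds for the $\rho_j$ and their semisimplifications. Propositions \ref{ss} and \ref{mixed} give Shafarevich morphisms $\sh_j\colon X_j\to\Sh_j$ for the $\rho_j$.

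By maximality, $X=\bigcap X_j$. Hence the fibres of $(\sh_j)_j\colon X\to\prod\Sh_j$ are compact, and their components have finite monodromy. This map is constant on test maps, so it is a local contraction everywhere. Proposition \ref{crit} completes the proof of Theorem \ref{A}.\qed

\section{Additional results}

\begin{proof}[Proof of Theorem \ref{B}]
Let $X'\to X$ be a desingularization by a log manifold. Up to its last paragraph, Section \ref{general} does not use maximality. It gives a finite \'etale cover $X''\to X'$ with Galois group $G$, partial compactifications $X''\subset X_j$, and a map $s=(\sh_j)_j\colon X''\to S=\prod\Sh_j$.

A connected Zariski closed set contracted by $s$ has finite monodromy. Conversely, suppose that $Y\subset X''$ has finite monodromy, and let $Z$ be a component of a resolution of $Y$. Since $\rho_j$ is maximal on $X_j$, the compactification $\bar Z$ maps into $X_j$, with finite monodromy. So $s$ is constant on $Z$, and hence on $Y$.

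The map $x\mapsto(s(gx))_{g\in G}$ descends to $X'\to G\backslash S^G$, which has the same property. It contracts the fibres of $X'\to X$, so it descends to $X$. Finally, the preimage in $X'$ of a connected Zariski closed subset of $X$ is connected and has the same monodromy.
\end{proof}

\begin{cor}
In Theorem \ref{A}, if $H=\ker\rho$ and the image of $\rho$ is torsion-free, then $\rho$ factors through $\pi_1(\Sh)$.
\end{cor}

\begin{proof}
We argue as in \cite{Bru}. The image acts properly discontinuously, hence freely, on the space $\tilde S$ of Proposition \ref{crit}. So $\tilde X^H$ is the pull-back of the covering $\tilde S\to\Sh$.
\end{proof}

\end{document}
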